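# Bott periodicity without the limit: torsion-free sheaves and algebraic K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety of dimension at least two over an infinite field. We prove that for every $r\ge 2$, the moduli stack of rank $r$ torsion-free sheaves on $X$ is motivically equivalent to the space of maps from $X$ to $BGL$. Neither a group completion nor a limit over the rank is needed, and the bounds on rank and dimension are sharp. We also obtain versions for reflexive sheaves, vector bundles, and stable sheaves.

## 1. Introduction

Larson and Vakil [LV] derive Bott periodicity from the geometry of the moduli stack of vector bundles on $\mathbb P^1$. In the appendix to [LV], Church concludes that as $r\to\infty$, algebraic maps $\mathbb P^1\to BGL(r)$ converge to the corresponding motivic mapping space. One would like to replace $\mathbb P^1$ by an arbitrary smooth projective variety $X$, so that its $K$-theory becomes the homotopy type of a classical moduli space. There is then no quiver description, and the moduli stacks are singular and reducible. Nevertheless, the answer is simpler in higher dimension than for curves: *once singularities in codimension two are allowed, rank two is as good as infinite rank.*

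The idea is as follows. To pass from sheaves to $K$-theory, we must be able to subtract $\mathcal O$. A sheaf need not have any sections, but we can always subtract $\mathcal O(-m)$ for $m\gg0$, by taking the cokernel of a general map. The maps with torsion-free cokernel form a vector bundle minus a subset whose codimension grows with $m$, even though the rank is fixed. Moreover, $\mathcal O(-m)^{2}$ can be deformed, through torsion-free sheaves, to $G\oplus\mathcal O$ for an ideal sheaf $G$. So we subtract $\mathcal O$ by subtracting $\mathcal O(-m)^2$ and adding $G$:

$$
\boxed{F\text{ of rank }r+1}\ \xleftarrow{\ \text{approximate isomorphism}\ }\ \boxed{s\colon \mathcal O(-m)^2\to F}\ \xrightarrow{\ \operatorname{coker}(s)\oplus G\ }\ \boxed{\text{rank }r}.
$$

**1.1. Standing assumptions.** We work over an infinite field $k$ of any characteristic. The variety $X$ is smooth, projective and geometrically connected, of dimension $n\ge1$. Fix a very ample $\mathcal O(1)$, and sections $x_0,\dots,x_n$ with no common zero. They define a finite flat morphism $\nu\colon X\to\mathbb P^n$.

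Presheaves take values in spaces, and are defined on affine $k$-schemes $T$ of finite type, possibly singular. Let $\Delta^\bullet$ be the algebraic simplices, and set
$$(\operatorname{Sing}\mathcal Y)(T)=|\mathcal Y(T\times\Delta^\bullet)|.$$
A morphism $\mathcal Y\times\mathbb A^1\to\mathcal Z$ induces a homotopy on $\operatorname{Sing}$. We write $\simeq$ for a chain of such $\mathbb A^1$-homotopies. A map of spaces is *$c$-connected* if it is bijective on $\pi_i$ for $i<c$ and surjective for $i=c$.

Let $K^X(T)=K(X\times T)$ be Quillen's $K$-theory space, and let $K^X_{(r)}\subset K^X$ be its rank $r$ part. On smooth schemes, $K^X_{(0)}$ is the motivic mapping space $\operatorname{Map}(X,BGL)$, because $\mathbb Z\times BGL$ represents $K$-theory [MV].

**1.2. Main result.** Let $\mathrm{TF}_r(X)$ be the stack of rank $r$ torsion-free sheaves on $X$.

**1.3. Theorem. —** *Suppose $n\ge2$ and $r\ge2$. For every $T$, the map $F\mapsto[F]$ gives a weak equivalence*
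$$\operatorname{Sing}\mathrm{TF}_r(X)(T)\xrightarrow{\ \sim\ }\operatorname{Sing}K^X_{(r)}(T).$$
*In particular, $F\mapsto[F]-r$ is a motivic equivalence $\mathrm{TF}_r(X)\to\operatorname{Map}(X,BGL)$.*

Both hypotheses are needed. On $\mathbb P^2$, no rank one torsion-free sheaf has $c_2<0$. On $\mathbb P^1$, torsion-free sheaves are locally free, so the class $c_{r+1}$ of the fiber at $\infty$ vanishes on $\mathrm{TF}_r$, but not on the mapping space.

**1.4. Corollary. —** *Suppose $n\ge2$ and $r\ge2$.*

*(a) Every class of rank $r$ in $K_0(X)$ is the class of a torsion-free sheaf. Two such sheaves have the same class if and only if they are joined by a chain of flat families of torsion-free sheaves over $\mathbb A^1$.*

*(b) For $i\ge1$ and any base point, $\pi_i\operatorname{Sing}\mathrm{TF}_r(X)(k)=K_i(X)$.*

*(c) If $k=\mathbb C$, the homotopy type of $\mathrm{TF}_r(X)$ is the rank $r$ part of the semi-topological $K$-theory space of $X$. If $X$ is a surface, each component is equivalent to a component of $\operatorname{Map}(X(\mathbb C),BU)$.*

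*(d) On $\mathbb P^n$, let $P$ be the Hilbert polynomial of any class of rank $r$. The stack of torsion-free sheaves with Hilbert polynomial $P$ is motivically equivalent to $BGL^{n+1}$. Over $\mathbb C$, its integral cohomology is the polynomial ring on the Chern classes of the complexes $R\Gamma(F(-i))$, $0\le i\le n$.*

One can insist on milder singularities at the price of larger rank.

**1.5. Theorem. —** *(a) If $n\ge3$ and $r\ge n+2$, then Theorem 1.3 holds for the stack of reflexive sheaves of rank $r$.*

*(b) For any $n\ge1$, let $\mathrm{Bun}_r(X)$ be the stack of rank $r$ vector bundles. Then the map $\operatorname{Sing}\mathrm{Bun}_r(X)(T)\to\operatorname{Sing}K^X_{(r)}(T)$ is $(r-2n-\dim T)$-connected.*

For example, bundles of rank at least $2n+1$ are classified up to $\mathbb A^1$-concordance by their classes in $K_0(X)$. For $X=\mathbb P^1$ and $r\to\infty$, part (b) is the unbased form of Church's comparison. Our proof does not use Bott periodicity for algebraic $K$-theory (compare the last paragraph of [LV]).

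In §7 we show that the whole homotopy type is seen, in the limit, by moduli of *stable* sheaves of any one rank $r\ge2$. This is a motivic analogue, in all dimensions $n\ge 2$, of Taubes's theorem on the stable topology of instanton moduli spaces [T].

**1.6. Earlier work.** The comparison of moduli stacks with mapping spaces goes back to Atiyah and Bott [AB] for curves. The real analogue of [LV] is treated in [BV]. For smooth *affine* $X$, the motivic comparison is the representability theorem of Morel and Asok–Hoyois–Wendt [AHW].

For projective curves, Hoskins and Pepin Lehalleur [HPL] compute the rational motive of the stack of coherent sheaves, and $\mathbb A^1$-connectedness is studied in [HY] and [DP]. Concordance of rank two bundles on $\mathbb P^2$ is studied in [AKW]. For general $X$, moduli-theoretic models of semi-topological $K$-theory are due to Friedlander and Walker [FW], who use all ranks and a group completion, and to Blanc [Bl], who uses all perfect complexes. For surfaces, independence of the rank is predicted at the level of Betti numbers by the stabilization conjecture of Coskun and Woolf [CW].

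Several of our tools are borrowed. Degenerating an extension to a direct sum is standard, and is used in [AKW] and [HY]. The treatment of $\operatorname{Sing}$ and of group completion follows [EHKSY] and [HJNTY]. Estimating a codimension by interpolation at many points is familiar from Vassiliev's method. Proposition 5.2 is in the spirit of Hartshorne's connectedness theorem [Ha], and the overall plan is that of the splitting and cancellation theorems of Serre and Bass.

**1.7.** *What is not proved here.* We do not treat finite fields or $\mathbb Z$. We do not claim that the bounds in Theorem 1.5 are optimal, or that $\mathrm{Bun}_r(X)$ is equivalent to $\operatorname{Map}(X,BGL(r))$ for finite $r$. The result of §7 concerns a limit, and gives no range for an individual moduli space of stable sheaves.

## 2. Approximate isomorphisms

**2.1.** *Definition.* A morphism of presheaves $p\colon\mathcal U\to\mathcal B$ is a *$q$-approximate isomorphism* if, for every affine $S\to\mathcal B$, its pullback is an open subscheme of a vector bundle over $S$, whose complement has codimension at least $q$ in every fiber.

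This is a variant of the class (nicely-$(q-1)$-conn) of [LV], with no smoothness assumption.

**2.2. Proposition. —** *If $p$ is a $q$-approximate isomorphism, then $\operatorname{Sing}\mathcal U(T)\to\operatorname{Sing}\mathcal B(T)$ is $c$-connected, where $c=q-1-\dim T$.*

*Proof.* The presheaf $\mathcal B$ is a homotopy colimit of affine schemes $S$, and $\mathcal U$ is the corresponding colimit of the $\mathcal U\times_{\mathcal B}S$. The functor $\operatorname{Sing}(-)(T)$ preserves homotopy colimits, and a homotopy colimit of $c$-connected maps is $c$-connected. So we may assume that $\mathcal B$ is a scheme. We then have a map of simplicial sets $p\colon U\to B$.

We claim that $p$ has the right lifting property for $\partial\Delta^i\subset\Delta^i$ when $i\le c$. Put $Y=T\times\Delta^i$, and let $Y_0\subset Y$ be the union of the faces. A lifting problem consists of a vector bundle $V$ on $Y$, a closed subset $Z\subset V$ of fiberwise codimension at least $q$, and compatible sections on the faces avoiding $Z$. These sections glue to a section on $Y_0$, which extends to a section $v$ on $Y$.

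Let $w_1,\dots,w_N$ generate the module of sections vanishing on $Y_0$. The map
$$(Y\setminus Y_0)\times\mathbb A^N\to V,\qquad (y,\lambda)\mapsto v(y)+\textstyle\sum\lambda_l w_l(y)$$
is affine-linear and surjective on each fiber. The preimage of $Z$ therefore has dimension at most $\dim Y+N-q<N$. As $k$ is infinite, a general $\lambda\in k^N$ solves the lifting problem.

It follows that $p$ has a section $u$ over the $c$-skeleton of $B$, passing through any prescribed vertex. It also follows that $up$ is homotopic to the inclusion on the $(c-1)$-skeleton of $U$. The first statement gives surjectivity on $\pi_i$ for $i\le c$, and the second gives injectivity for $i<c$. $\square$

## 3. Moduli spaces of sheaves with bounded singularities

**3.1. The stacks $\mathcal M^j_r$.** Let $F$ be a $T$-flat coherent sheaf on $X\times T$. Since $X$ is smooth and projective, $F$ has a finite resolution by vector bundles. Hence the sets
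$$\Sigma_i(F)=\{y\in X\times T:\operatorname{Tor}_i(F,k(y))\ne0\}$$
are closed. By flatness, their formation commutes with base change on $T$.

For $1\le j\le n$, let $\mathcal M^j(T)$ be the groupoid of those $F$ such that, on every geometric fiber,
$$\dim\Sigma_i(F)\le n-i-j\qquad\text{for all }i\ge1.$$
A set of negative dimension is empty. Let $\mathcal M^j_r$ be the rank $r$ part. By the Auslander–Buchsbaum formula, the condition says that each fiber has depth at least $\min(j,\operatorname{codim}x)$ at each point $x$. Thus $j=1$ means torsion-free, $j=2$ means reflexive, and $j=n$ means locally free.

By the long exact sequence for Tor, these sheaves are closed under extensions and under kernels of surjections.

Let $\mathcal M^j_r[m_0]\subset\mathcal M^j_r$ consist of the families with $m_0$-regular fibers. We always take $m_0\ge0$ so large that $\mathcal O_X$ is $m_0$-regular. The presheaf $\mathcal M^j_r$ is the increasing union of the $\mathcal M^j_r[m_0]$. For $m\ge m_0$, the spaces $H^0(F(m))$ form a vector bundle over $\mathcal M^j_r[m_0]$, by cohomology and base change.

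**3.2. Splitting an extension.** Let $0\to F'\to F\to F''\to0$ be an exact sequence of sheaves in $\mathcal M^j(T)$. Pull it back to $T\times\mathbb A^1$, and push it out along multiplication by the coordinate $t$ on $F'$. We obtain a family $F_t$ in $\mathcal M^j(T\times\mathbb A^1)$, with
$$F_1=F,\qquad F_0=F'\oplus F''.$$
It comes with maps $F\to F_t\to F''$ whose composite is the given surjection. At $t=0$, the first map lands in the summand $F''$. The construction is functorial.

**3.3.** *Definition.* Let $A$ be a vector bundle on $X$, and let $F\in\mathcal M^j(T)$. For $s\colon A\to F$, let $D(s)$ be the set of points $y$ at which $A\otimes k(y)\to F\otimes k(y)$ is not injective. Call $s$ *admissible* if $\Sigma_1(F)\cup D(s)$ has dimension at most $n-j-1$ on every geometric fiber.

**3.4. Lemma. —** *Admissibility is an open condition on $T$. An admissible $s$ is injective, its cokernel lies in $\mathcal M^j(T)$, and both statements persist after base change.*

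*Proof.* Let $C$ be the cone of $s$, which is a perfect complex. We have $\operatorname{Tor}_i(C,k(y))=\operatorname{Tor}_i(F,k(y))$ for $i\ge2$. Also $\operatorname{Tor}_1(C,k(y))\ne0$ exactly on $\Sigma_1(F)\cup D(s)$. This set is therefore closed, and openness follows from semicontinuity of fiber dimension for the proper map $X\times T\to T$.

If $s$ is admissible, it is generically injective on each fiber, hence injective on each fiber. So $s$ is injective with $T$-flat cokernel. The computation of Tor shows that the cokernel lies in $\mathcal M^j(T)$. $\square$

**3.5. Two spaces of admissible maps.** Fix $2\le a\le n+1$ and $m\ge \max(m_0,1)$, and put
$$A=\mathcal O(-m)^a,\qquad f=(x_0^m,\dots,x_{a-1}^m)\colon A\to\mathcal O.$$
Define
$$\mathcal C=\{(F,s):F\in\mathcal M^j_{r+1}[m_0],\ \ s\colon A\to F\text{ is admissible}\},$$
$$\mathcal C'=\{(F,s):F\in\mathcal M^j_{r}[m_0],\ \ (s,f)\colon A\to F\oplus\mathcal O\text{ is admissible}\}.$$
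Let $p\colon\mathcal C\to\mathcal M^j_{r+1}[m_0]$ and $p'\colon\mathcal C'\to\mathcal M^j_r[m_0]$ be the maps forgetting $s$.

**3.6. Proposition. —** *Suppose $r\ge a+j-1$.*

*(a) If $j<n$ and $m\ge m_0+q-1$, then $p$ and $p'$ are $q$-approximate isomorphisms.*

*(b) If $j=n$ and $a=n+1$, then $p$ and $p'$ are $(r-2n+1)$-approximate isomorphisms.*

*Proof.* By Lemma 3.4, both spaces are open in vector bundles. So we may work with a single sheaf $F$ over an algebraically closed field. Let $h=\dim\operatorname{Hom}(A,F)$. Let $D$ denote $D(s)$ in the case of $p$, and $D((s,f))$ in the case of $p'$. Since $\Sigma_1(F)$ is already small enough, only the part of $D$ in the locally free locus $X^\circ$ of $F$ matters.

For $1\le\kappa\le\rho$, the non-injective maps from a $\kappa$-dimensional space to a $\rho$-dimensional space have codimension $\rho-\kappa+1$. We use this to partition $X^\circ$ into locally closed sets $Z$, on each of which "$x\in D$" is a condition of constant codimension $e_Z$ on the value $s(x)$.

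- For $p$, take $Z=X^\circ$. Then $e_Z=r-a+2$.
- For $p'$, the condition is that $s(x)$ is not injective on $\ker f(x)$. Where $f\ne0$, we get $e_Z=r-a+2$. The locus where $f=0$ has dimension at most $n-a$, and there $e_Z=r-a+1$.

In every case $\dim Z-e_Z\le n-j-1$.

(a) The sheaf $F(m_0)$ is globally generated, and $\mathcal O(m-m_0)$ separates any $q$ points. So the values of $s$ at $q$ distinct points can be prescribed independently. Hence
$$W=\{(s,y_1,\dots,y_q):\text{the }y_l\text{ are distinct points of }D\cap Z\}$$
has dimension at most $h+q(n-j-1)$.

If $s$ lies in the complement of our open set, then $\dim(D\cap Z)\ge n-j\ge1$ for some $Z$. The fiber of $W$ over such an $s$ has dimension at least $q(n-j)$. These $s$ therefore form a set of dimension at most $h-q$.

(b) Now $f$ vanishes nowhere, and $e_Z=r-n+1$. The pairs $(s,y)$ with $y\in D$ form a set of dimension $h+n-(r-n+1)$, which gives the bound. $\square$

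**3.7.** *Remark.* The difference between (a) and (b) explains why [LV] needs $r\to\infty$ and Theorem 1.3 does not. A cokernel fails to be locally free as soon as there is one bad point. It acquires torsion only when there is a whole divisor of bad points. For $n\ge2$, that is a condition of unbounded codimension.

## 4. The limit $r\to\infty$

**4.1. Proposition. —** *For $1\le j\le n$, the maps $F\mapsto[F]-r$ induce a weak equivalence*
$$\operatorname{colim}_r\ \operatorname{Sing}\mathcal M^j_r(T)\xrightarrow{\ \sim\ }\operatorname{Sing}K^X_{(0)}(T),$$
*where the transition maps are $F\mapsto F\oplus\mathcal O$.*

*Proof.* We may assume that $T$ is connected. Direct sum makes $M=\operatorname{Sing}\mathcal M^j(T)$ an $E_\infty$-monoid.

We first identify its group completion. Let $\mathcal E(T)$ be the exact category of the sheaves in $\mathcal M^j(T)$. It contains the vector bundles, and each of its objects has a finite resolution by vector bundles. Quillen's resolution theorem [Q] gives $K(\mathcal E(T))\simeq K(X\times T)$.

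Recall that $K(\mathcal E)=\Omega|iS_\bullet\mathcal E|$, where $iS_l\mathcal E$ is the groupoid of filtered objects $F_1\subset\dots\subset F_l$ with subquotients in $\mathcal E$ [W]. Forming split filtrations gives a simplicial map from the bar construction of $(\mathcal M^j,\oplus)$ to $iS_\bullet\mathcal E$. In each degree, the map $(\mathcal M^j)^l\to iS_l\mathcal E$ is an $\mathbb A^1$-homotopy equivalence of presheaves. Its inverse takes graded pieces, and the homotopy is the Rees construction $\sum_i t^iF_i[t]$, with its evident filtration.

Now apply $\operatorname{Sing}(-)(T)$. Realization commutes with finite products, and with loops of pointed connected spaces. We conclude that
$$M^{\rm gp}=\Omega BM\simeq\operatorname{Sing}K^X(T).$$

Next we identify $M^{\rm gp}$ with the telescope of $M$ under $\oplus\,\mathcal O$. By [BEHKSY, Prop. 5.1], the telescope of an $E_\infty$-monoid along an element is its localization at that element, provided that the cyclic permutation of three copies of the element is homotopic to the identity. Here the permutation is a matrix in $SL_3(\mathbb Z)$. It is a product of elementary matrices, and so is joined to the identity in $SL_3(k[t])$. Thus the telescope is $M[\mathcal O^{-1}]$.

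Finally, $M[\mathcal O^{-1}]$ is a group. Any $F\in\mathcal M^j(T)$ is a quotient of some $\mathcal O(-m)^b$, and $\mathcal O(-m)$ is a subbundle of $\mathcal O^{n+1}$. By §3.2, $F$ is therefore a summand of $\mathcal O^{(n+1)b}$ in the monoid $\pi_0M$. So the telescope is $M^{\rm gp}$, and we finish by taking rank zero parts. $\square$

## 5. Subtracting $\mathcal O$

Keep the notation $f\colon A\to\mathcal O$ of §3.5.

**5.1.** *Definition.* A *factorization of $f$* is a diagram
$$A\xrightarrow{\ \sigma\ }E\xrightarrow{\ \pi\ }\mathcal O,\qquad\pi\sigma=f,$$
with $E$ in $\mathcal M^j$. Factorizations make sense in families, so we can speak of $\mathbb A^1$-homotopies between them. An *exchange* for $f$ in $\mathcal M^j$ is a sheaf $G\in\mathcal M^j_{a-1}(k)$, together with a chain of $\mathbb A^1$-homotopies of factorizations
$$(A,\ \mathrm{id},\ f)\ \simeq\ (G\oplus\mathcal O,\ (0,f),\ \mathrm{pr}_2).$$

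Suppose $(E,\sigma,\pi)$ is a factorization over $k$, and $\operatorname{im}\pi$ lies in $\mathcal M^j$. Applying §3.2 to $E\to\operatorname{im}\pi$ gives
$$(E,\sigma,\pi)\ \simeq\ (\ker\pi\oplus\operatorname{im}\pi,\ (0,f),\ \mathrm{pr}_2).\tag{1}$$

**5.2. Proposition. —** *For every $m\ge1$, an exchange exists in each of the following cases:*

*(a) $a=n+1$, and $j$ is arbitrary;*

*(b) $a=2$ and $j=1$.*

*Proof.* In case (a), $f$ is surjective. So (1) is an exchange, with $G=\ker f$ a vector bundle.

For (b), it suffices to treat $X=\mathbb P^n$, since pullback by the finite flat map $\nu$ preserves flat families of torsion-free sheaves. For nonzero ideal sheaves $J,I\subset\mathcal O$ with $I\supset\operatorname{im}f$, write
$$[J,I]=(J\oplus I,\ (0,f),\ \mathrm{pr}_2).$$
The kernel of $f$ is $\mathcal O(-2m)$, which is isomorphic to an ideal sheaf. By (1), $(A,\mathrm{id},f)$ is homotopic to some $[J,I]$. If $I=\mathcal O$, we are done, with $G=J$. Otherwise we lower $\dim V(I)$ in three steps.

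First, choose $g\in SL_{n+1}(k)$ so that $V(g^*J)$ contains no irreducible component of $V(I)$. This is a nonempty open condition on $g$, and $SL_{n+1}(k)$ is Zariski dense because $k$ is infinite. Writing $g$ as a product of elementary matrices, we obtain a path $g_t\colon\mathbb A^1\to SL_{n+1}$ from $1$ to $g$. The family $[g_t^*J,I]$ allows us to replace $J$ by $g^*J$.

Second, keep $E=J\oplus I$ and $\sigma=(0,f)$ fixed, and deform $\pi$ through the maps $(u,v)\mapsto tu+v$. These are all factorizations of $f$. At $t=1$, the map $\pi$ fits into the exact sequence
$$0\to J\cap I\to J\oplus I\to J+I\to0.$$

Third, apply (1). Altogether we have reached $[J\cap I,\ J+I]$. Here $J\cap I\ne0$, and $V(J+I)=V(J)\cap V(I)$ is empty or has smaller dimension than $V(I)$. After finitely many repetitions, the second ideal is $\mathcal O$. $\square$

**5.3. The subtraction map.** Given an exchange, define
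$$\Phi\colon\mathcal C\to\mathcal M^j_r,\qquad(F,s)\mapsto\operatorname{coker}(s)\oplus G,$$
$$\iota\colon\mathcal C'\to\mathcal C,\qquad(F,s)\mapsto(F\oplus\mathcal O,\ (s,f)).$$
The map $\Phi$ is well defined by Lemma 3.4. By construction, $p\iota=p'\oplus\mathcal O$.

**5.4. Proposition. —** *We have*

*(i) $\Phi\oplus\mathcal O\simeq p$ as maps $\mathcal C\to\mathcal M^j_{r+1}$;*

*(ii) $\Phi\iota\simeq p'$ as maps $\mathcal C'\to\mathcal M^j_r$.*

*Proof.* (i) Use the exchange, and then §3.2:
$$\operatorname{coker}(s)\oplus G\oplus\mathcal O\ \simeq\ \operatorname{coker}(s)\oplus A\ \simeq\ F.$$

(ii) Let $(E_t,\sigma_t,\pi_t)$ be one of the homotopies in the exchange. For $(F,s)$ in $\mathcal C'$, consider
$$(s,\sigma_t)\colon A\to F\oplus E_t.$$
Its composite with $1\oplus\pi_t$ is $(s,f)$, so $D((s,\sigma_t))\subset D((s,f))$. Also $\Sigma_1(F\oplus E_t)=\Sigma_1(F)\cup\Sigma_1(E_t)$. Hence $(s,\sigma_t)$ is admissible for all $t$, and its cokernel defines a morphism $\mathcal C'\times\mathbb A^1\to\mathcal M^j_r$.

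At the beginning of the chain, $\sigma=\mathrm{id}$, and the cokernel is $F$. At the end, it is $\operatorname{coker}((s,f))\oplus G=\Phi\iota(F,s)$. $\square$

## 6. Proof of the main results

Theorems 1.3 and 1.5 follow from the next statement.

**6.1. Theorem. —** *Consider the map $\operatorname{Sing}\mathcal M^j_r(T)\to\operatorname{Sing}K^X_{(r)}(T)$.*

*(a) If $j=1<n$ and $r\ge2$, it is a weak equivalence.*

*(b) If $j<n$ and $r\ge n+j$, it is a weak equivalence.*

*(c) If $j=n$, it is $(r-2n-\dim T)$-connected.*

*Proof.* Take $a=2$ in case (a), and $a=n+1$ otherwise. Put $c=\infty$ in cases (a) and (b). In case (c), put $c=r-2n-\dim T$, which we may assume is nonnegative. In all cases $r\ge a+j-1$, and exchanges exist by Proposition 5.2.

For a finite complex $L$, write $[L,\mathcal Y]$ for the set of free homotopy classes of maps $L\to\operatorname{Sing}\mathcal Y(T)$. We claim that
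$$\oplus\,\mathcal O\colon[L,\mathcal M^j_r]\to[L,\mathcal M^j_{r+1}]\tag{2}$$
is surjective for $\dim L\le c$, and injective for $\dim L<c$.

Since $L$ is finite, any map or homotopy defined on $L$ factors through the $m_0$-regular part for some $m_0$. Once $m_0$ is fixed, Propositions 2.2 and 3.6 apply. In cases (a) and (b), they make $p$ and $p'$ as highly connected as we wish, by taking $m$ large. In case (c), they make $p$ and $p'$ $c$-connected.

For surjectivity, lift a class $\gamma\in[L,\mathcal M^j_{r+1}[m_0]]$ to $\tilde\gamma\in[L,\mathcal C]$. By Proposition 5.4(i), $\Phi\tilde\gamma$ is a preimage of $\gamma$.

For injectivity, suppose that $\alpha\oplus\mathcal O=\beta\oplus\mathcal O$. Choose $m_0$ so that $\alpha$ and $\beta$ come from $\mathcal M^j_r[m_0]$, and the equality holds in $[L,\mathcal M^j_{r+1}[m_0]]$. Lift $\alpha$ and $\beta$ to $\tilde\alpha,\tilde\beta\in[L,\mathcal C']$. Then $p\iota\tilde\alpha=p\iota\tilde\beta$. As $p$ is $(\dim L+1)$-connected, $\iota\tilde\alpha=\iota\tilde\beta$. Proposition 5.4(ii) now gives
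$$\alpha=\Phi\iota\tilde\alpha=\Phi\iota\tilde\beta=\beta\quad\text{in }[L,\mathcal M^j_r].$$
This proves the claim.

The claim also holds for every larger rank. By Proposition 4.1, the map $[L,\mathcal M^j_r]\to[L,K^X_{(r)}]$ is therefore surjective for $\dim L\le c$ and injective for $\dim L<c$.

It remains to pass from free to based homotopy classes. Taking $L$ to be a point settles $\pi_0$. Now let $L=S^i$ with $1\le i\le c$. A based sphere that is freely null-homotopic is trivial in $\pi_i$. This gives injectivity on $\pi_i$ for $i<c$.

For surjectivity, an element of $\pi_i$ of the target is freely homotopic to the image of some sphere in the source. That sphere lies in the correct component, by injectivity on $\pi_0$, so we may take it to be based. The target is a union of components of a grouplike $E_\infty$-space. In it, freely homotopic based spheres are equal in $\pi_i$. $\square$

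**6.2. The motivic statement.** If $T$ is smooth, then $K(X\times T)\to K(X\times T\times\Delta^i)$ is an equivalence for all $i$ [Q]. In cases (a) and (b) we thus have
$$\operatorname{Sing}\mathcal M^j_r(T)\xrightarrow{\ \sim\ }K^X_{(r)}(T)$$
for all smooth affine $T$. The same map is defined for every smooth $T$, since flat families are perfect complexes. It is a Zariski-local equivalence. Hence $\mathcal M^j_r\to K^X_{(r)}\simeq\operatorname{Map}(X,BGL)$ is a motivic equivalence. This completes the proofs of Theorems 1.3 and 1.5.

**6.3.** *Proof of Corollary 1.4.* Parts (a) and (b) are the case $T=\operatorname{Spec}k$ of §6.2.

For (c), topological realization is the colimit-preserving extension of $T\mapsto T(\mathbb C)$ to presheaves. It assigns to an algebraic stack its usual homotopy type, and it turns $\mathcal Y\to\operatorname{Sing}\mathcal Y$ into an equivalence [Bl]. The realization of $K^X$ is the semi-topological $K$-theory space of [Bl], which agrees with that of Friedlander and Walker by [AH]. So the first assertion follows from Theorem 1.3. For a smooth projective surface, the map from semi-topological to topological $K$-theory is an isomorphism on $\pi_i$ for $i\ge1$ [FHW]. This gives the second assertion.

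For (d), the projective bundle theorem [Q] shows that the pushforwards of the twists $F(-i)$, $0\le i\le n$, give an equivalence $K(\mathbb P^n\times T)\simeq K(T)^{n+1}$. Fixing the Hilbert polynomial amounts to fixing the rank in each factor. Each factor is then motivically $BGL$, with realization $BU$. $\square$

## 7. Consequences for stable sheaves

In this section $n\ge2$ and $r\ge2$. Let $\mathcal M^{\rm st}_r\subset\mathrm{TF}_r(X)$ be the open substack of geometrically slope-stable sheaves. Taubes stabilizes by gluing in instantons. We use elementary transformations along a divisor, a device going back to Maruyama.

**7.1. The correspondence.** For each $d\ge1$, choose by Bertini a geometrically integral divisor $D_d=V(g_d)$ in $|\mathcal O(d)|$. Given $s\colon\mathcal O(-m)\to F$, let
$$F_s=\operatorname{coker}\big((s,g_d)\colon\mathcal O(-m)\to F\oplus\mathcal O(d-m)\big).$$
There is an exact sequence
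$$0\to F\to F_s\to\mathcal O_{D_d}(d-m)\to0.$$
In particular $[F_s]=[F]+\tau_{d,m}$, where $\tau_{d,m}=[\mathcal O(d-m)]-[\mathcal O(-m)]$.

Let $\mathcal B$ be the stack of $m_0$-regular rank $r$ torsion-free sheaves with a fixed Hilbert polynomial. For $m\ge m_0$, let $\mathcal H_{d,m}$ be the stack of pairs $(F,s)$, with $F$ in $\mathcal B$ and $F_s$ torsion-free and geometrically stable. We get maps
$$\mathcal B\longleftarrow\mathcal H_{d,m}\longrightarrow\mathcal M^{\rm st}_r.\tag{3}$$

**7.2. Lemma. —** *There is a $d_0$ with the following property. For $d\ge d_0$ and any $q$, the left arrow of (3) is a $q$-approximate isomorphism for all $m\gg0$.*

*Proof.* Torsion-freeness and geometric stability are open conditions, so we need only estimate a codimension on geometric fibers. Let $\delta=\deg X$, and let $\eta$ be the generic point of $D_d$. We have $\mu(F_s)=\mu(F)+d\delta/r$. Since $\mathcal B$ is bounded, we can choose $d_0$ so that $\mu_{\max}(F)<\mu(F_s)$ for all $F$ in $\mathcal B$ and all $d\ge d_0$. Fix such a $d$.

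If $s$ is nonzero in $F\otimes k(\eta)$, then $F_s$ is torsion-free by Lemma 3.4. Suppose that in addition $F_s$ is not stable. Take a saturated subsheaf $S'\subset F_s$ of rank $\rho$, with $0<\rho<r$ and $\mu(S')\ge\mu(F_s)$. Put $S=S'\cap F$, which is saturated in $F$.

By the choice of $d_0$, we have $S\ne S'$. So $S'/S$ is a nonzero subsheaf of $\mathcal O_{D_d}(d-m)$, and agrees with it at $\eta$. This has two consequences. First,
$$\deg S\ge\rho\,\mu(F_s)-d\delta,$$
a bound independent of $m$. Second, $F/S=F_s/S'$ at $\eta$. The map $F\to F/S$ therefore extends to $F_s$ near $\eta$. By the definition of $F_s$, this forces $s$ to vanish in $(F/S)\otimes k(\eta)$.

By Grothendieck's lemma [HL, Lemma 1.7.9], the torsion-free quotients of sheaves in $\mathcal B$ with slope bounded above form a bounded family. So for each $F$, the possible quotients $F/S$ are parametrized by a scheme of dimension at most $e$, where $e$ is independent of $F$ and $m$. We include $S=0$, to account for the case where $F_s$ has torsion.

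For a fixed $S$, vanishing of $s$ in $(F/S)\otimes k(\eta)$ imposes at least $m-m_0+1$ independent conditions. To see this, evaluate at that many points of $D_d$ where $F/S$ is locally free. The bad $s$ therefore have codimension at least $m-m_0+1-e$. $\square$

Now let $T$ be connected, and let $L$ be a connected finite complex. Any map $\alpha\colon L\to\operatorname{Sing}\mathrm{TF}_r(X)(T)$ factors through some $\mathcal B$. By Lemma 7.2 and Proposition 2.2, for $d\gg0$ and then $m\gg0$, the correspondence (3) gives a map
$$h_{d,m}\colon[L,\mathcal B]\to[L,\mathcal M^{\rm st}_r].$$
By additivity, the class of $h_{d,m}(\alpha)$ in $K$-theory is that of $\alpha$, translated by $\tau_{d,m}$. Translation by $\tau_{d,m}$ is a self-equivalence of $K^X_{(r)}$.

**7.3. Theorem (stable topology of moduli of stable sheaves). —**

*(a) Let $\gamma\in[L,K^X_{(r)}]$. For $d\gg0$ and then $m\gg0$, the class $\gamma+\tau_{d,m}$ comes from $[L,\mathcal M^{\rm st}_r]$.*

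*(b) Suppose $\alpha,\beta\in[L,\mathcal M^{\rm st}_r]$ have the same image in $[L,K^X_{(r)}]$. For $d\gg0$ and then $m\gg0$, we have $h_{d,m}(\alpha)=h_{d,m}(\beta)$ in $[L,\mathcal M^{\rm st}_r]$.*

*Proof.* (a) By Theorem 1.3, $\gamma$ comes from a class $\alpha\in[L,\mathcal B]$ for some $\mathcal B$. Take $h_{d,m}(\alpha)$.

(b) By Theorem 1.3, $\alpha$ and $\beta$ are homotopic in $\mathrm{TF}_r(X)$, and hence in some $\mathcal B$. Apply $h_{d,m}$ for that $\mathcal B$. $\square$
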